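\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand\NN{{\mathbb N}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\EE{{\mathbb E}}
\newcommand\vf{\varphi}
\newcommand\ve{\varepsilon}
\newcommand\cC{{\mathcal C}}
\newcommand\fl[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Euler fluctuations of the asymmetric zero-range process]{Non-equilibrium Euler fluctuations of the\\ asymmetric zero-range process in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the asymmetric zero-range process on $\ZZ^d$, $d\ge1$, with a bounded concave rate, started from a local equilibrium and observed on the hyperbolic time scale. We prove that at all times, including after shocks have formed, the density fluctuation field converges to the initial white noise transported by the characteristics of the conservation law. The proof rests on a time-dependent version of the traffic equation. We also show that a second class particle follows the characteristics in every dimension.
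\end{abstract}

\maketitle

\section{Introduction}

A hydrodynamic limit is a law of large numbers, and the form of the corresponding central limit theorem has long been predicted: the fluctuations of the density should obey the hydrodynamic equation linearized around its solution \cite{Spohn,KL}. Out of equilibrium this is hard to confirm, because the law of the system is unknown and the usual replacement lemmas are too rough on the scale of the fluctuations. For diffusive systems without duality, it was proved by Chang and Yau \cite{CY} in dimension one. In dimension $d\le3$, it was proved by Jara and Menezes \cite{JM} for weakly asymmetric exclusion and recently by Landim and Sethuraman \cite{LS} for gradient exclusion processes.

\medskip

Asymmetric systems raise a different question. Their hydrodynamic equation is a hyperbolic conservation law, derived for attractive systems on $\ZZ^d$ by Rezakhanlou \cite{R91}, and its solutions develop shocks. One expects that the randomness of the dynamics is invisible on this time scale, so that the initial fluctuations are simply carried along the characteristics and accumulate on the shocks. This is well understood in equilibrium, see for instance \cite{Bal,Gon,CLO}. Out of equilibrium, the results that we know for a nonlinear flux are all one-dimensional. G\"artner and Presutti \cite{GP} and Ferrari and Fontes \cite{FF} treated a single shock in nearest-neighbour exclusion. General initial profiles were reached by Rezakhanlou \cite{R02} for totally asymmetric exclusion and by Sepp\"al\"ainen \cite{Sep} for Hammersley's process. These last two works are the closest to ours. Both rely on a microscopic Hopf--Lax formula, which is a special feature of those models.

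\medskip

In this article we prove the prediction for zero-range processes in every dimension. The jump law is any finite range law with a drift, the rate is any bounded, non-decreasing, concave function, the initial profile may be discontinuous, and there is no restriction on time. Along the way we show that a second class particle follows the characteristics, which Rezakhanlou \cite{R95} proved in dimension one.

Our starting point is the work of Bernardin, Gon\c calves, Jim\'enez-Oviedo and Scotta \cite{BGJS} on the stationary state of a boundary driven zero-range process. There the nonlinear system is reduced to one random walk: as in Jackson's networks \cite{Jac}, the fugacity solves a linear \emph{traffic equation}, and the maximum principle confines it between its boundary values. We show that this reduction survives away from stationarity, where the law is no longer product. The fugacity becomes a random field, which solves a linear equation whose coefficient is read from the trajectory. Its maximum principle bounds the variance created by the dynamics by the Dirichlet energy of a function attached to one second class particle. We then prove that this energy vanishes. In place of the ordering of particles used in dimension one, we use the subharmonicity of this function for the jump law.

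Some other ingredients have known origins. Writing a derivative of the semigroup through a random walk in a dynamic environment is in the spirit of Helffer--Sj\"ostrand and Naddaf--Spencer \cite{HS,NS}. Comparing a second class particle with a small macroscopic amount of extra mass goes back at least to \cite{R95}. The transport of a discrete gradient by a dual walk appears, in dimension one, in Biskup's work \cite{Bis}.

\medskip

Section \ref{sec:model} introduces the model and states the results. The traffic equation and the variance estimate are proved in Section \ref{sec:props}. Section \ref{sec:second} deals with the second class particle and Section \ref{sec:fluct} with the fluctuations. Appendix \ref{app} collects what we need about the conservation law.

\section{Model and statement of results}\label{sec:model}

\subsection{The model}

\subsubsection{The asymmetric zero-range process}

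Fix $d\ge1$ and a probability $p$ on $\ZZ^d\setminus\{0\}$ whose support is finite and generates the group $\ZZ^d$. We assume that the drift $m=\sum_z zp(z)$ is not zero. The rate $g:\NN_0\to[0,\infty)$ satisfies
\begin{equation}\label{eq:g}
g(0)=0<g(1),\qquad g\text{ is non-decreasing, concave and bounded.}
\end{equation}
Examples are $\mathbf 1_{k\ge1}$, $\min(k,c)$ and $1-e^{-ck}$. Put $\vf^*=\sup g$ and $r(k)=g(k+1)-g(k)$. Then $r$ is non-increasing and $0\le r\le g(1)$.

The process $(\xi_t)_{t\ge0}$ on $\NN_0^{\ZZ^d}$, speeded up by $N$, has generator
\[
(L_Nf)(\xi)=N\sum_{x,z\in\ZZ^d}p(z)\,g(\xi(x))\,\big[f(\xi-\delta_x+\delta_{x+z})-f(\xi)\big].
\]
We use the usual graphical construction. Each site $x$ carries a Poisson process of rate $N\vf^*$ with independent marks $(a,z)$, where $a$ is uniform on $(0,\vf^*)$ and $z$ has law $p$. At such a mark a particle moves from $x$ to $x+z$ if $a\le g(\xi(x))$. Almost surely, the evolution in a bounded space-time window depends on finitely many initial coordinates. All copies of the process use the same marks, so the order between configurations is preserved.

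For $0\le\vf<\vf^*$, let $\nu_\vf$ be the law on $\NN_0$ given by
\[
\nu_\vf(k)=\frac{\vf^k}{Z(\vf)\,g(k)!},\qquad g(k)!=g(1)\cdots g(k),\quad g(0)!=1,
\]
where $Z(\vf)$ is the normalisation. These laws increase stochastically with $\vf$, and $\nu_\vf^{\otimes\ZZ^d}$ is invariant \cite{And}. The mean $R(\vf)$ of $\nu_\vf$ is an increasing bijection from $[0,\vf^*)$ onto $[0,\infty)$. We write $\Phi=R^{-1}$, and $\chi(\rho)$ for the variance of $\nu_{\Phi(\rho)}$.

A Borel function $\rho_0$ on $\RR^d$ is an \emph{admissible profile} if it is continuous almost everywhere and takes values in a compact interval $[\rho_-,\rho_+]\subset(0,\infty)$. Unless stated otherwise, the variables $\xi_0(x)$ are independent with laws $\nu_{\Phi(\rho_0(x/N))}$, and $\EE$ denotes the expectation for the resulting process. This process is dominated by the stationary one with density $\rho_+$. In particular every moment of $\xi_t(x)$ is bounded uniformly in $N$, $t$ and $x$.

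\subsubsection{The hydrodynamic equation and its characteristics}

Let $\rho_t$ be the entropy solution of
\begin{equation}\label{eq:pde}
\partial_t\rho+m\cdot\nabla\Phi(\rho)=0
\end{equation}
with initial condition $\rho_0$. We use the hydrodynamic limit in the following form. It follows from the convergence in probability proved in \cite{R91} and the moment bound above.

\begin{thm}[Rezakhanlou \cite{R91}]\label{thm:hydro}
Let $\rho_0$ be a continuous admissible profile. For $t\ge0$ and $H\in C_c(\RR^d)$,
\[
\lim_{N\to\infty}\frac1{N^d}\sum_xH(\tfrac xN)\,\EE[\xi_t(x)]=\int H(u)\rho_t(u)\,du .
\]
\end{thm}

Put $\ell(u)=m\cdot u/|m|^2$. By a \emph{line} we mean a set $u+\RR m$, which we identify with $\RR$ through the coordinate $\sigma=\ell$. Equation \eqref{eq:pde} is solved line by line. Let $\Psi(v)=\sup_{\rho\ge0}\{\Phi(\rho)-v\rho\}$ and, on a given line, let $h_0$ be a primitive of $-\rho_0$. Since $\Phi$ is strictly concave (Lemma \ref{lem:flow}), the Hopf--Lax formula \cite{Lax} gives $\rho_t=-\partial_\sigma h_t$, where for all $0\le s<t$
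\begin{equation}\label{eq:HL}
h_t(\sigma)=\min_{\sigma'\in\RR}\Big\{h_s(\sigma')+(t-s)\,\Psi\Big(\frac{\sigma-\sigma'}{t-s}\Big)\Big\}.
\end{equation}
Let $q_{s,t}(\sigma)$ be the smallest minimiser, and set
\[
W_{s,t}(\sigma')=\sup\{\sigma:\ q_{s,t}(\sigma)\le\sigma'\}.
\]
Doing this on every line defines a Borel map $W_{s,t}:\RR^d\to\RR^d$. We let $W_{t,t}$ be the identity. The curve $t\mapsto W_{s,t}(u)$ is the forward generalized characteristic \cite{Daf}: it has velocity $\Phi'(\rho)m$ until it meets a shock, and then it moves with the shock.

The following facts are essentially classical and are proved in Appendix \ref{app}. We write $\cC$ for the set of smooth functions on $\RR^d$ whose first and second derivatives are bounded.

\begin{lem}\label{lem:flow}
Let $\rho_0$ be admissible and $0\le s<t$.
\begin{itemize}
\item[a)] $\Phi''<0$ on $(0,\infty)$.
\item[b)] On each line, $W_{s,t}$ is non-decreasing and
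\[
(t-s)\Phi'(\rho_+)\le W_{s,t}(\sigma)-\sigma\le(t-s)\Phi'(\rho_-).
\]
It is continuous on the line if $s>0$ or if $\rho_0$ is continuous. Moreover $W_{s,t}\circ W_{0,s}=W_{0,t}$.
\item[c)] Let $\rho_0^k$ be profiles on $\RR$, with values in a common compact subset of $(0,\infty)$, which converge a.e.\ to the restriction of $\rho_0$ to a line. If $\sigma_k\to\sigma$ and $W_{s,t}$ is continuous at $\sigma$ on this line, then $W^k_{s,t}(\sigma_k)\to W_{s,t}(\sigma)$.
\item[d)] Let $G\in C_c^\infty(\RR^d)$, and let $\rho^\ve_t$ be the solution started from $\rho_0+\ve G$. For small $|\ve|$, the functions $\rho_t^\ve-\rho_t$ vanish outside a fixed ball. For $H\in\cC$,
\[
\lim_{\ve\to0}\frac1\ve\int H\,(\rho_t^\ve-\rho_t)\,du=\int G\;(H\circ W_{0,t})\,du .
\]
\end{itemize}
\end{lem}

\subsubsection{The second class particle}

For functions on $\ZZ^d$ we write $\langle f,h\rangle_N=N^{-d}\sum_xf(x)h(x)$ and
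\begin{gather*}
Pf(x)=\sum_zp(z)f(x+z),\qquad A_N=N(P-I),\\
\Gamma_N(f,h)(x)=N\sum_zp(z)\,[f(x+z)-f(x)]\,[h(x+z)-h(x)].
\end{gather*}
The adjoint of $A_N$ is denoted by $A_N^*$. We put $\Gamma_N(f)=\Gamma_N(f,f)$, so that
\begin{equation}\label{eq:cdc}
\Gamma_N(f)=A_N(f^2)-2fA_Nf .
\end{equation}
A function $H$ on $\RR^d$ is identified with $x\mapsto H(x/N)$. For $H\in\cC$ we have $A_NH=m\cdot\nabla H+O(1/N)$ uniformly, and $A_N\ell=1$.

Add one particle at site $x$ at time $s$. The new process differs from $\xi$ by a single particle, the \emph{second class particle}, whose position we call $X_t$. It uses only marks that $\xi$ ignores. Hence, given the trajectory of $\xi$, it is a random walk which jumps from $y$ to $y+z$ at rate $Nr(\xi_\cdot(y))p(z)$. We denote this conditional expectation by $E^\xi_{s,x}$. For a fixed final time $t$ and $H\in\cC$, set
\[
U^H_s(x)=E^\xi_{s,x}\big[H(X_t/N)\big],\qquad 0\le s\le t .
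\]
This random function solves
\begin{equation}\label{eq:back}
\partial_sU_s^H(x)+r(\xi_s(x))\,A_NU^H_s(x)=0,\qquad U^H_t=H .
\end{equation}
The number of jumps of $X$ is dominated by a Poisson variable with mean $Ng(1)t$. Consequently there is a constant $C=C(H,t)$ such that, for every trajectory,
\begin{equation}\label{eq:speed}
|U^H_s-H|\le C,\qquad\text{and}\qquad |U_s^H(x)|\le Ce^{-|x|}\ \text{ for }|x|\ge CN\ \text{ if }H\in C_c^\infty(\RR^d).
\end{equation}

\subsection{The traffic equation out of stationarity}

A product measure with fugacities $\vf(x)$ satisfies
\begin{equation}\label{eq:GNZ}
E\big[g(\xi(x))f(\xi-\delta_x)\big]=\vf(x)\,E[f(\xi)],
\end{equation}
a discrete form of the Georgii--Nguyen--Zessin identity. The dynamics destroys the product form, but it preserves this identity if the fugacity is allowed to be random.

\begin{prop}\label{prop:traffic}
Let $\vf_+<\vf^*$, let $\vf_0:\ZZ^d\to[0,\vf_+]$ have finite support, and start the process from $\bigotimes_x\nu_{\vf_0(x)}$. Let $\vf_t$ be the bounded solution of the traffic equation
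\begin{equation}\label{eq:traffic}
\partial_t\vf_t(x)=r(\xi_t(x))\,A_N^*\vf_t(x).
\end{equation}
Then $0\le\vf_t\le\vf_+$ and, for every $x$ and every function $f\ge0$ on finite configurations,
\begin{equation}\label{eq:palm}
\EE\big[g(\xi_t(x))\,f(\xi_t-\delta_x)\big]=\EE\big[\vf_t(x)\,f(\xi_t)\big].
\end{equation}
\end{prop}

\begin{rem}
For a solution of $A_N^*\vf=0$ the coefficient $r$ drops out of \eqref{eq:traffic}. With boundary terms coming from reservoirs, this is the stationary traffic equation of \cite{BGJS}.
\end{rem}

Proposition \ref{prop:traffic} reduces the fluctuations of the whole system to a one-particle problem.

\begin{prop}\label{prop:var}
Let $\rho_0$ be admissible. There is a constant $C=C(g,\rho_+)$ such that, for all $t\ge0$, $H\in C_c^\infty(\RR^d)$ and finitely supported $G:\ZZ^d\to\RR$,
\begin{multline*}
\Var\Big(\sum_xH(\tfrac xN)\xi_t(x)-\sum_xG(x)\xi_0(x)\Big)\\
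\le C\sum_x\EE\big[(U^H_0(x)-G(x))^2\big]+\Phi(\rho_+)\int_0^t\sum_x\EE\big[\Gamma_N(U_s^H)(x)\big]\,ds .
\end{multline*}
\end{prop}

\subsection{Results}

\subsubsection{Microscopic characteristics}

\begin{thm}\label{thm:second}
Let $\rho_0$ be admissible, $0\le s<t$ and $u\in\RR^d$. Assume that almost every point of the line $u+\RR m$ is a continuity point of $\rho_0$, and that the restriction of $W_{s,t}$ to this line is continuous at $u$. Then the second class particle added at $\fl{Nu}$ at time $s$ satisfies
\[
\lim_{N\to\infty}X_t/N=W_{s,t}(u)\quad\text{in probability.}
\]
\end{thm}

By Fubini's theorem and Lemma \ref{lem:flow} b), the assumptions hold for almost every $u$. They hold for every $u$ when $\rho_0$ is continuous.

\subsubsection{Euler fluctuations}

The density fluctuation field is
\[
\mathcal Y^N_t(H)=\frac1{N^{d/2}}\sum_xH(\tfrac xN)\big(\xi_t(x)-\EE[\xi_t(x)]\big),\qquad H\in C_c^\infty(\RR^d).
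\]
For a bounded Borel function $G$ with compact support, we define $\bar{\mathcal Y}^N_0(G)$ in the same way at time $0$, replacing $G(x/N)$ by the average $G_N(x)$ of $G$ over the cell $N^{-1}(x+[0,1)^d)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $d\ge1$, assume \eqref{eq:g}, and let $\rho_0$ be admissible. For every $t\ge0$ and $H\in C_c^\infty(\RR^d)$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\EE\Big[\big(\mathcal Y^N_t(H)-\bar{\mathcal Y}^N_0(H\circ W_{0,t})\big)^2\Big]=0 .
\end{equation}
Consequently the finite-dimensional distributions of $(\mathcal Y^N_t(H))_{t,H}$ converge to those of the centred Gaussian field with covariance
\[
E\big[\mathcal Y_t(H)\mathcal Y_s(G)\big]=\int\chi(\rho_0(u))\,H(W_{0,t}(u))\,G(W_{0,s}(u))\,du .
\]
\end{thm}

Thus $\mathcal Y_t$ is the image of the initial white noise under $W_{0,t}$. As long as $\rho$ is smooth, it solves the linearized equation $\partial_t\mathcal Y+m\cdot\nabla(\Phi'(\rho)\mathcal Y)=0$. For a step profile the flow $W_{0,t}$ is explicit, and we obtain the following.

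\begin{cor}
Let $\rho_0=\alpha$ on $\{\ell<0\}$ and $\rho_0=\beta$ on $\{\ell\ge0\}$, with $\alpha,\beta>0$.
\begin{itemize}
\item[a)] If $\alpha<\beta$, put $c=\frac{\Phi(\beta)-\Phi(\alpha)}{\beta-\alpha}$ and $D=\chi(\alpha)(\Phi'(\alpha)-c)+\chi(\beta)(c-\Phi'(\beta))$. Then
\[
\Var\mathcal Y_t(H)=\chi(\alpha)\int_{\ell<ct}H^2+\chi(\beta)\int_{\ell>ct}H^2+t\,|m|\,D\int_{\ell=ct}H^2\,dS ,
\]
so the shock front carries a $(d-1)$-dimensional white noise.
\item[b)] If $\alpha>\beta$, then
\[
\Var\mathcal Y_t(H)=\chi(\alpha)\int_{\ell<\Phi'(\alpha)t}H^2+\chi(\beta)\int_{\ell>\Phi'(\beta)t}H^2 ,
\]
so the field vanishes inside the rarefaction fan.
\end{itemize}
\end{cor}

\begin{rem}
The field is centred at its exact mean. This is the natural choice for $d\ge2$, where the expected correction of order $1/N$ to \eqref{eq:pde} is not negligible with respect to $N^{-d/2}$. For their one-dimensional models, \cite{R02,Sep} also obtain the hydrodynamic centring, which we do not prove. We do not address tightness in path space either.
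\end{rem}

\section{Proof of Propositions \ref{prop:traffic} and \ref{prop:var}}\label{sec:props}

\begin{proof}[Proof of Proposition \ref{prop:traffic}]
Consider a walk that runs backwards in time from $(t,x)$ and jumps from $y$ to $y-z$ at rate $Nr(\xi_\cdot(y))p(z)$. Then $\vf_t(x)$ is the mean of $\vf_0$ at its position at time $0$. This gives $0\le\vf_t\le\vf_+$.

Introduce the operators
\[
(a_xf)(\xi)=g(\xi(x))f(\xi-\delta_x),\qquad (b_xf)(\xi)=f(\xi+\delta_x),\qquad (r_xf)(\xi)=r(\xi(x))f(\xi),
\]
with $(a_xf)(\xi)=0$ if $\xi(x)=0$. Directly from the definitions,
\[
L_N=N\sum_{x,z}p(z)\,a_x(b_{x+z}-b_x),\qquad a_xa_y=a_ya_x,\qquad b_xa_y=a_yb_x+\mathbf 1_{x=y}\,r_y .
\]
It follows that
\begin{equation}\label{eq:comm}
L_Na_y=a_yL_N+N\sum_zp(z)\,(a_{y-z}-a_y)\,r_y .
\end{equation}

Fix $k\ge0$, and let $B_k$ be the space of bounded functions that vanish outside the configurations with exactly $k$ particles. The operator $L_N$ is bounded on $B_k$, and $a_y$ maps $B_k$ into $B_{k+1}$. For $f\in B_k$ put $I_t(y,f)=\EE[(a_yf)(\xi_t)]$. By \eqref{eq:comm},
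\begin{equation}\label{eq:ode}
\frac d{dt}I_t(y,f)=I_t(y,L_Nf)+N\sum_zp(z)\big[I_t(y-z,r_yf)-I_t(y,r_yf)\big].
\end{equation}
The process $\vf_t(y)$ is adapted, bounded and Lipschitz in $t$. By the product rule and \eqref{eq:traffic}, the quantity $I'_t(y,f)=\EE[\vf_t(y)f(\xi_t)]$ also solves \eqref{eq:ode}. Moreover $I_0=I'_0$ by \eqref{eq:GNZ}. Gronwall's lemma, applied to the supremum of $|I_t(y,f)-I'_t(y,f)|$ over $y\in\ZZ^d$ and over the unit ball of $B_k$, gives $I_t=I_t'$. Summing over $k$ and using monotone convergence, we obtain \eqref{eq:palm}.
\end{proof}

We write $V^H_s(\xi,x)$ for the expectation of $U^H_s(x)$ when the process starts from $\xi$ at time $s$. By the Markov property,
\begin{equation}\label{eq:V}
V_s^H(\xi_s,x)=\EE\big[U^H_s(x)\,\big|\,\xi_s\big].
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:var}]
Put $\vf_+=\Phi(\rho_+)$. We first remove the initial particles outside a finite box containing the support of $G$, so that Proposition \ref{prop:traffic} applies.

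Let $F=\sum_xH(x/N)\xi_t(x)$, and let $f_s(\xi)$ be the mean of $F$ when the process starts from $\xi$ at time $s$. By the definition of the second class particle,
\begin{equation}\label{eq:deriv}
f_s(\xi+\delta_x)-f_s(\xi)=V^H_s(\xi,x).
\end{equation}
The process $f_s(\xi_s)$ is a square integrable martingale that ends at $F$. Hence the variance in the statement equals
\begin{equation}\label{eq:split}
\Var\Big(f_0(\xi_0)-\sum_xG(x)\xi_0(x)\Big)+\EE\big[(F-f_0(\xi_0))^2\big].
\end{equation}

By \eqref{eq:deriv}, a jump from $x$ to $x+z$ changes $f_s$ by $V^H_s(\xi-\delta_x,x+z)-V^H_s(\xi-\delta_x,x)$. The second term in \eqref{eq:split} is therefore
\[
\int_0^t\sum_x\EE\Big[g(\xi_s(x))\,\Gamma_N\big(V^H_s(\xi_s-\delta_x,\cdot)\big)(x)\Big]ds
=\int_0^t\sum_x\EE\Big[\vf_s(x)\,\Gamma_N\big(V^H_s(\xi_s,\cdot)\big)(x)\Big]ds ,
\]
where we used \eqref{eq:palm}. This is the role of the traffic equation: on the left each site sees a different configuration, while on the right all sites see the same one. The bound $\vf_s\le\vf_+$, formula \eqref{eq:V} and Jensen's inequality now give the second term of the statement.

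For the first term we need a Poincar\'e inequality for $\nu_\vf$, $\vf\le\vf_+$. Choose $\kappa>1$ with $\kappa\vf_+<\vf^*$. For $\psi:\NN_0\to\RR$, the Cauchy--Schwarz inequality gives
\[
(\psi(k)-\psi(0))^2\le\frac1{\kappa-1}\sum_{j<k}\kappa^{k-j}(\psi(j+1)-\psi(j))^2 .
\]
Since $g$ is non-decreasing, $\nu_\vf(j+i)\le\nu_\vf(j)\vf^i/g(i)!$. Thus
\[
\Var_{\nu_\vf}(\psi)\le\frac{Z(\kappa\vf_+)}{\kappa-1}\sum_j\nu_\vf(j)\,(\psi(j+1)-\psi(j))^2 .
\]
By tensorisation and \eqref{eq:deriv}, the first term in \eqref{eq:split} is at most $C\sum_x\EE[(V^H_0(\xi_0,x)-G(x))^2]$. We conclude again by \eqref{eq:V} and Jensen's inequality.

Finally, let the box increase to $\ZZ^d$. The truncated processes are dominated by $\xi$ and eventually agree with it on any bounded space-time window. Both sides of the inequality then converge by dominated convergence, using \eqref{eq:speed} for the right-hand side.
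\end{proof}

\section{Proof of Theorem \ref{thm:second}}\label{sec:second}

We begin with the order properties of \eqref{eq:back}. Concavity of $g$ enters in items b) and c).

\begin{lem}\label{lem:mono}
Let $H,K\in\cC$ and $0\le s\le t$.
\begin{itemize}
\item[a)] If $|A_NH|\le A_NK$, then $|A_NU^H_s|\le A_NU^K_s$. In particular $A_NK\ge0$ implies $A_NU^K_s\ge0$. If $H$ has compact support, then $\sum_x|A_NU_s^H(x)|\le\sum_x|A_NH(x)|$.
\item[b)] If $A_NH\ge0$, then $V^H_s(\xi,x)$ is non-increasing in $\xi$.
\item[c)] Let $A_NH\ge0$, and let $\xi_0\le\xi_0'$ be fixed configurations such that $n=\xi_0'-\xi_0$ has finite support. Then
\[
\sum_xn(x)V^H_0(\xi_0',x)\le\EE\Big[\sum_xH(\tfrac xN)\big(\xi'_t(x)-\xi_t(x)\big)\Big]\le\sum_xn(x)V^H_0(\xi_0,x).
\]
\end{itemize}
\end{lem}

\begin{proof}
Applying $A_N$ to \eqref{eq:back}, we see that the bounded function $w_s=A_NU^H_s$ solves
\[
-\partial_sw_s(x)=N\sum_zp(z)\,r(\xi_s(x+z))\,w_s(x+z)-Nr(\xi_s(x))\,w_s(x),\qquad w_t=A_NH .
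\]
Read backwards in time, this is the forward Kolmogorov equation of a walk with bounded rates. It preserves positivity and contracts the $\ell^1$ norm. Applying the first property to $K\pm H$ proves a).

Let $\xi\le\xi'$ be two coupled trajectories, with solutions $U,U'$ of \eqref{eq:back}. By Duhamel's formula,
\[
U_s(x)-U'_s(x)=E^\xi_{s,x}\int_s^t\big[r(\xi_\tau(X_\tau))-r(\xi'_\tau(X_\tau))\big]\,A_NU'_\tau(X_\tau)\,d\tau .
\]
This is non-negative, because $r$ is non-increasing and $A_NU'\ge0$ by a). Taking expectations gives b).

For c), pass from $\xi_0$ to $\xi'_0$ by adding one particle at a time. Adding a particle at $x$ to a configuration $\zeta$ with $\xi_0\le\zeta\le\xi'_0$ contributes $V^H_0(\zeta,x)$ to the middle term, and we apply b).
\end{proof}

Let $\cC_+$ be the set of $H\in\cC$ with $m\cdot\nabla H\ge1$. For such $H$, we have $A_NH\ge0$ when $N$ is large. Every $H\in\cC$ is the difference $(H+C\ell)-C\ell$ of two elements of $\cC_+$. Statements that are linear in $H$ therefore need to be checked only on $\cC_+$.

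The functions $u\mapsto\EE[U^H_s(\fl{Nu})]$ are locally bounded, uniformly in $N$, by \eqref{eq:speed}. We say that they converge \emph{weakly} if their integrals against every bounded Borel function with compact support converge. It is enough to test against non-negative functions in $C_c^\infty(\RR^d)$.

\begin{lem}\label{lem:zero}
If $\rho_0$ is continuous and $H\in\cC$, then $\EE[U^H_0(\fl{N\cdot})]$ converges weakly to $H\circ W_{0,t}$.
\end{lem}

\begin{proof}
Take $H\in\cC_+$, a non-negative $G\in C_c^\infty(\RR^d)$, and a small $\ve\ne0$. Couple $\xi_0$ monotonically, and independently at different sites, with a configuration $\xi_0^\ve$ associated to the profile $\rho_0+\ve G$. Then
\[
\frac{\xi_0^\ve(x)-\xi_0(x)}\ve=G(\tfrac xN)+e(x).
\]
The variables $e(x)$ are independent and centred, their variances are bounded by a constant depending on $\ve$, and they vanish unless $x/N\in B:=\operatorname{supp}G$. By Lemma \ref{lem:mono} c), for $\ve>0$,
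\begin{equation}\label{eq:chord}
\frac1\ve\,\EE\big[\langle H,\xi_t^\ve-\xi_t\rangle_N\big]\le\EE\big[\langle G+e,U^H_0\rangle_N\big].
\end{equation}
For $\ve<0$ the reverse inequality holds. In both cases $U^H_0$ is computed along the trajectory of $\xi$.

We claim that $\EE|\langle e,U_0^H\rangle_N|\to0$. Put $Q=k^{-1}\sum_{j<k}P^j$ and write
\[
\langle e,U_0^H\rangle_N=\langle Q^*e,U_0^H\rangle_N-\langle e,QU_0^H-U_0^H\rangle_N .
\]
The walk with law $p$ is transient, so the entries of $Q$ are at most $C/k$. Hence $\EE[(Q^*e)(x)^2]\le C/k$, and by \eqref{eq:speed} the first term is at most $Ck^{-1/2}$ in $L^1$ for $N\ge k$. For the second term, Lemma \ref{lem:mono} a) gives
\[
0\le QU_0^H-U_0^H\le\frac1N\sum_{j<k}P^jA_NU^H_0 .
\]
Choose $\psi\in C_c^\infty(\RR^d)$, non-negative and equal to $1$ near $B$. For large $N$,
\[
\langle\mathbf 1_B,QU^H_0-U^H_0\rangle_N\le\frac kN\langle\psi,A_NU^H_0\rangle_N=\frac kN\langle A_N^*\psi,U^H_0\rangle_N\le\frac{Ck}N .
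\]
Since $QU^H_0-U^H_0$ is also bounded on $B$, the Cauchy--Schwarz inequality bounds the second term by $C(k/N)^{1/2}$ in $L^1$. Letting $N\to\infty$ and then $k\to\infty$ proves the claim.

The discrepancies between $\xi^\ve$ and $\xi$ start in $NB$, and each one moves as a second class particle. On the left of \eqref{eq:chord} we may therefore cut off $H$ outside a large ball, with a vanishing error. By Theorem \ref{thm:hydro}, that side converges to $\ve^{-1}\int H(\rho^\ve_t-\rho_t)$. Thus, for small $\ve>0$,
\begin{align*}
\frac1\ve\int H(\rho_t^\ve-\rho_t)&\le\liminf_{N\to\infty}\EE\big[\langle G,U_0^H\rangle_N\big]\\
&\le\limsup_{N\to\infty}\EE\big[\langle G,U_0^H\rangle_N\big]\le\frac1\ve\int H(\rho_t-\rho_t^{-\ve}).
\end{align*}
We let $\ve\to0$ and use Lemma \ref{lem:flow} d).
\end{proof}

This perturbation argument cannot be repeated at a time $s>0$, where the law is not product. We use instead the fact that the sequence of sites visited by the second class particle does not depend on $\xi$.

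\begin{lem}\label{lem:s}
If $\rho_0$ is continuous, $H\in\cC$ and $0<s<t$, then $\EE[U^H_s(\fl{N\cdot})]$ converges weakly to $H\circ W_{s,t}$.
\end{lem}

\begin{proof}
Take $H\in\cC_+$, and let $f$ be the weak limit of $\EE[U^H_s(\fl{N\cdot})]$ along a subsequence. We must show that $f=H\circ W_{s,t}$ almost everywhere.

Start the second class particle from $\fl{Nu}$ at time $0$. Construct it from a random walk $(S_n)$ with step law $p$ and from standard exponential variables $(\mathsf e_n)$, all independent and independent of $\xi$. The particle leaves $S_n$ when the integral of $Nr(\xi_\cdot(S_n))$ since its arrival reaches $\mathsf e_n$. Let $J$ be its number of jumps up to time $s$, so that $X_s=S_J$.

Apply Lemma \ref{lem:zero}, with final time $s$, to $K$ and $K^2$, where $K\in C_c^\infty(\RR^d)$. Expanding the square, we find for every bounded Borel set $B$ that
\[
\int_B\EE\Big[\big(K(X_s/N)-K(W_{0,s}(u))\big)^2\Big]du\longrightarrow0 .
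\]
Together with the law of large numbers for $(S_n)$ and the Poisson bound on $J$, this gives
\begin{equation}\label{eq:J}
J/N\longrightarrow\ell(W_{0,s}(u))-\ell(u)
\end{equation}
in measure, for the product of Lebesgue measure on $B$ and the underlying probability.

Condition on $\xi$. By Lemma \ref{lem:mono} a), $U^H_s(S_n)$ is a submartingale with bounded increments for the filtration $\sigma(S_j,\mathsf e_j:\,j\le n)$. The variable $J$ is an integrable stopping time for this filtration. Also $U^H_0(\fl{Nu})=E^\xi[U^H_s(S_J)]$. By optional stopping, for every $n$,
\[
E^\xi\big[U^H_s(S_{J\wedge n})\big]\le U^H_0(\fl{Nu})\le E^\xi\big[U^H_s(S_{J\vee n})\big].
\]

Take $n=\fl{\tau N}$ with $\tau>0$, and let $B$ be a bounded Borel subset of $\{u:\ell(W_{0,s}(u))<\ell(u)+\tau\}$. Take expectations in the right inequality and integrate over $B$. By \eqref{eq:J}, \eqref{eq:speed} and the Poisson bound, we may replace $J\vee n$ by $n$ with a vanishing error. Now $(S_n-S_0)/N$ is independent of $\xi$ and tends to $\tau m$. Lemma \ref{lem:zero} and the continuity of translations in $L^1$ then give
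\[
\int_BH(W_{0,t}(u))\,du\le\int_Bf(u+\tau m)\,du .
\]
In the same way, the left inequality gives the reverse bound for subsets of $\{u:\ell(W_{0,s}(u))>\ell(u)+\tau\}$.

Write $v=u+\tau m$ and $v_\tau=W_{0,s}(v-\tau m)$, and recall that $W_{0,t}=W_{s,t}\circ W_{0,s}$. We have shown that for almost every $v$ and every rational $\tau>0$,
\[
f(v)\ge H(W_{s,t}(v_\tau))\ \text{ if }\ell(v_\tau)<\ell(v),\qquad f(v)\le H(W_{s,t}(v_\tau))\ \text{ if }\ell(v_\tau)>\ell(v).
\]
By Lemma \ref{lem:flow} b), the function $\tau\mapsto\ell(v_\tau)$ is continuous, exceeds $\ell(v)$ at $\tau=0$, and tends to $-\infty$. So $v_\tau$ approaches $v$ from either side along suitable rational values of $\tau$. Since $W_{s,t}$ is continuous on the line of $v$, we get $f(v)=H(W_{s,t}(v))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
For large $k$ consider the $k$-Lipschitz admissible profiles
\[
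\rho^{k,+}(v)=\frac1k+\sup_{v'}\{\rho_0(v')-k|v-v'|\},\qquad\rho^{k,-}(v)=-\frac1k+\inf_{v'}\{\rho_0(v')+k|v-v'|\}.
\]
Let $\EE^{k,\pm}$ and $W^{k,\pm}$ be the corresponding expectations and flows. If $y\in\ZZ^d$ and $|y|\le N/k^2$, then
\[
\rho^{k,-}(\tfrac{x+y}N)\le\rho_0(\tfrac xN)\le\rho^{k,+}(\tfrac{x+y}N)\quad\text{for all }x .
\]
Take $H\in\cC_+$. Monotone coupling, Lemma \ref{lem:mono} b) and translation invariance give
\[
\EE^{k,+}\big[U^H_s(\fl{Nu}+y)\big]-\frac C{k^2}\le\EE\big[U^H_s(\fl{Nu})\big]\le\EE^{k,-}\big[U^H_s(\fl{Nu}+y)\big]+\frac C{k^2},
\]
where the errors come from translating $H$ by $y/N$.

Average over $y$ and let $N\to\infty$. By Lemmas \ref{lem:zero} and \ref{lem:s}, the outer expectations converge to the averages of $H\circ W^{k,\pm}_{s,t}$ over the ball with centre $u$ and radius $k^{-2}$. Let $u_k$ be any point of this ball. The restrictions of $\rho^{k,\pm}$ to the line of $u_k$ converge to the restriction of $\rho_0$ to the line of $u$ at every continuity point of $\rho_0$, hence almost everywhere. Lemma \ref{lem:flow} c) shows that $W^{k,\pm}_{s,t}(u_k)\to W_{s,t}(u)$. Letting $k\to\infty$, we conclude that
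\[
\lim_{N\to\infty}\EE\big[H(X_t/N)\big]=H(W_{s,t}(u)).
\]
By linearity this holds for all $H\in\cC$, which proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:fluct}

By Theorem \ref{thm:second} and Jensen's inequality, for every bounded $K\in\cC$, every $s\in[0,t)$ and almost every $u$,
\begin{equation}\label{eq:strong}
\lim_{N\to\infty}\EE\Big[\big(U^K_s(\fl{Nu})-K(W_{s,t}(u))\big)^2\Big]=0 .
\end{equation}
This will control the first term in Proposition \ref{prop:var}. For the second term, \eqref{eq:cdc} and Lemma \ref{lem:mono} a) give, for $H\in C_c^\infty(\RR^d)$,
\begin{equation}\label{eq:apriori}
\langle1,\Gamma_N(U^H_s)\rangle_N=-2\langle U^H_s,A_NU^H_s\rangle_N\le2\|H\|_\infty\langle1,|A_NH|\rangle_N\le C(H).
\end{equation}
We need to improve this bound to $o(1)$. To do so we cut $H$ into order $M$ pieces of height $1/M$. Each piece has energy of order $M^{-2}$. Because characteristics do not split after time $0$, distant pieces become orthogonal in the limit.

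\begin{prop}\label{prop:energy}
For $H\in C_c^\infty(\RR^d)$ and $0<s<t$,
\[
\lim_{N\to\infty}\EE\big[\langle1,\Gamma_N(U^H_s)\rangle_N\big]=0 .
\]
\end{prop}

\begin{proof}
We drop the index $s$ from $U$. By Lemma \ref{lem:flow} b), the function $w=\ell\circ W_{s,t}$ is locally bounded, and it is continuous and non-decreasing on every line. Hence $\lambda=m\cdot\nabla w$ is a non-negative Radon measure, obtained by integrating the Stieltjes measures $dw$ over the lines. By continuity on lines, the chain rule holds:
\begin{equation}\label{eq:chain}
m\cdot\nabla(\Theta\circ w)=\Theta'(w)\,\lambda\qquad\text{for }\Theta\in C^1(\RR).
\end{equation}

\smallskip
\emph{Step 1: decomposition of $H$.}
Let $\theta\ge0$ be smooth and supported in $(-1,1)$, with $\sum_{j\in\ZZ}\theta(\cdot-j)=1$. Fix $M\ge1$ and put
\begin{gather*}
\theta_j(\sigma)=\theta(M\sigma-j),\qquad\Theta_j(\sigma)=\int_{-\infty}^\sigma\theta_j,\qquad\lambda_j=\theta_j(w)\,\lambda,\\
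H_j(u)=\int_{-\infty}^0\theta_j(\ell(u)+\sigma)\,(m\cdot\nabla H)(u+\sigma m)\,d\sigma .
\end{gather*}
Then $\sum_j\lambda_j=\lambda$, and $\lambda_i$ and $\lambda_j$ are mutually singular when $|i-j|\ge2$. The functions $H_j$ belong to $\cC$, finitely many of them are non-zero, and $\sum_jH_j=H$. With $C_0=1+\|m\cdot\nabla H\|_\infty$ we have
\[
|H_j|\le C_0/M,\qquad|m\cdot\nabla H_j|\le C_0\,\theta_j\circ\ell .
\]
Let $K_j=\Theta_j\circ\ell+C_M\,\ell/N$. If the constant $C_M$ is large enough, Taylor's formula gives, for all $N$,
\begin{equation}\label{eq:dom}
|A_NH_j|\le C_0\,A_NK_j,\qquad|A_N(H_j^2)|\le\frac{2C_0^2}M\,A_NK_j .
\end{equation}

\smallskip
\emph{Step 2: the energy of one piece.}
Let $\psi\in C_c^\infty(\RR^d)$ be non-negative. We claim that
\begin{equation}\label{eq:piece}
\limsup_{N\to\infty}\EE\big[\langle\psi,\Gamma_N(U^{H_j})\rangle_N\big]\le\frac{4C_0^2}M\int\psi\,d\lambda_j .
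\end{equation}
By \eqref{eq:cdc},
\[
\langle\psi,\Gamma_N(U^{H_j})\rangle_N=\langle A_N^*\psi,(U^{H_j})^2\rangle_N-2\langle\psi\,U^{H_j},A_NU^{H_j}\rangle_N .
\]
The functions $A_N^*\psi$ converge uniformly to $-m\cdot\nabla\psi$ and are supported in a fixed ball. By \eqref{eq:strong} for $H_j$ and for $H_j^2$, we may replace $(U^{H_j})^2$ by $U^{H_j^2}$ in the first term, with an error vanishing in $L^1$. That term then becomes $\langle\psi,A_NU^{H_j^2}\rangle_N$. Using \eqref{eq:dom}, Lemma \ref{lem:mono} a) and $|U^{H_j}|\le C_0/M$, we get
\[
\EE\big[\langle\psi,\Gamma_N(U^{H_j})\rangle_N\big]\le\frac{4C_0^2}M\,\EE\big[\langle\psi,A_NU^{K_j}\rangle_N\big]+o(1).
\]
Finally, by \eqref{eq:speed}, \eqref{eq:strong} and \eqref{eq:chain},
\begin{align*}
\EE\big[\langle\psi,A_NU^{K_j}\rangle_N\big]&=\EE\big[\langle A_N^*\psi,U^{\Theta_j\circ\ell}\rangle_N\big]+O(1/N)\\
&\longrightarrow-\int(m\cdot\nabla\psi)\,\Theta_j(w)\,du=\int\psi\,d\lambda_j .
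\end{align*}
This proves \eqref{eq:piece}.

\smallskip
\emph{Step 3: summing the pieces.}
By \eqref{eq:speed} there is $\psi\in C_c^\infty(\RR^d)$, with values in $[0,1]$ and independent of $M$, such that $\langle1-\psi,\Gamma_N(U^H)\rangle_N\to0$ uniformly in the trajectory. Put
\[
\mathcal E_{ij}(\psi)=\EE\big[\langle\psi,\Gamma_N(U^{H_i},U^{H_j})\rangle_N\big],
\]
so that $\EE[\langle\psi,\Gamma_N(U^H)\rangle_N]=\sum_{i,j}\mathcal E_{ij}(\psi)$.

Let $|i-j|\ge2$ and $\ve>0$. Since $\lambda_i$ and $\lambda_j$ are mutually singular Radon measures, there is a smooth $\zeta:\RR^d\to[0,1]$ with $\int\psi\zeta\,d\lambda_i\le\ve$ and $\int\psi(1-\zeta)\,d\lambda_j\le\ve$. By the Cauchy--Schwarz inequality,
\[
|\mathcal E_{ij}(\psi)|\le\big(\mathcal E_{ii}(\psi\zeta)\,\mathcal E_{jj}(\psi)\big)^{1/2}+\big(\mathcal E_{ii}(\psi)\,\mathcal E_{jj}(\psi(1-\zeta))\big)^{1/2}.
\]
Using \eqref{eq:piece} and letting $\ve\to0$, we find that $\mathcal E_{ij}(\psi)\to0$ as $N\to\infty$.

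For $|i-j|\le1$ we use $2|\mathcal E_{ij}|\le\mathcal E_{ii}+\mathcal E_{jj}$. Altogether,
\[
\limsup_{N\to\infty}\EE\big[\langle\psi,\Gamma_N(U^H)\rangle_N\big]\le3\sum_j\frac{4C_0^2}M\int\psi\,d\lambda_j=\frac{12C_0^2}M\int\psi\,d\lambda .
\]
Since $M$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $t=0$ is immediate, so let $t>0$. The function $G=H\circ W_{0,t}$ is bounded and has compact support. Apply Proposition \ref{prop:var} with its cell averages $G_N$. The expectation in \eqref{eq:main} is at most
\[
C\int\EE\Big[\big(U^H_0(\fl{Nu})-G_N(\fl{Nu})\big)^2\Big]du+\Phi(\rho_+)\int_0^t\EE\big[\langle1,\Gamma_N(U^H_s)\rangle_N\big]\,ds .
\]
Since $G_N(\fl{N\cdot})\to G$ in $L^2(\RR^d)$, the first term vanishes by \eqref{eq:strong} and \eqref{eq:speed}. The second vanishes by Proposition \ref{prop:energy}, the bound \eqref{eq:apriori} and dominated convergence. This proves \eqref{eq:main}.

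For any bounded Borel function $G$ with compact support, $\bar{\mathcal Y}^N_0(G)$ is a sum of independent centred variables. Its variance tends to $\int\chi(\rho_0)G^2$, and the sum of the fourth moments of its terms is $O(N^{-d})$. Lyapunov's theorem and the Cram\'er--Wold device give the convergence of the finite-dimensional distributions.
\end{proof}

\appendix

\section{Characteristics of the hydrodynamic equation}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
a) Strict concavity is due to Bal\'azs and Sepp\"al\"ainen \cite{BS}. We include a short argument. Suppose that $\Phi''(\rho)=0$ for some $\rho>0$, and let $\rho'\mapsto a+b\rho'$ be the tangent at this point. The mean of $g$ under $\nu_\vf$ is $\vf$, so the power series
\[
\sum_{k\ge0}\big(g(k)-a-bk\big)\frac{\vf^k}{g(k)!}=Z(\vf)\big(\vf-a-bR(\vf)\big)
\]
has a zero of order at least three at $\Phi(\rho)$. By \eqref{eq:g}, its coefficients are not all zero and change sign at most twice. This contradicts Descartes' rule of signs for power series \cite[Part V]{PS}, which bounds the number of positive zeros inside the disc of convergence, counted with multiplicity, by the number of sign changes. So $\Phi''$ does not vanish on $(0,\infty)$. It is negative because $\Phi$ is increasing and bounded.

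\smallskip
b) By a), $\Psi$ is $C^1$ and strictly convex on $(0,\Phi'(0))$, with $\Psi'=-(\Phi')^{-1}$. The slopes of $h_s$ lie in $[-\rho_+,-\rho_-]$. Hence every minimiser $\sigma'$ in \eqref{eq:HL} has velocity $(\sigma-\sigma')/(t-s)$ in $[\Phi'(\rho_+),\Phi'(\rho_-)]$. This gives the bounds on $W_{s,t}$, which is non-decreasing by definition.

By strict convexity, minimising segments do not cross: if $\sigma_1<\sigma_2$, every minimiser for $\sigma_1$ is at most every minimiser for $\sigma_2$. So the minimiser is unique for all but countably many $\sigma$, and
\begin{equation}\label{eq:inv}
\begin{aligned}
\sigma<W_{s,t}(\sigma')&\ \Longrightarrow\ \text{all minimisers for $\sigma$ are }\le\sigma',\\
\sigma>W_{s,t}(\sigma')&\ \Longrightarrow\ \text{all minimisers for $\sigma$ are }>\sigma'.
\end{aligned}
\end{equation}

If $W_{s,t}$ jumps at $\sigma'$, then $\sigma'$ is a minimiser for two different values of $\sigma$. Then $h_s$ is touched from below at $\sigma'$ by two functions which are $C^1$ near $\sigma'$ and have different slopes there. This is impossible if $s=0$ and $\rho_0$ is continuous, since $h_0$ is then $C^1$. It is also impossible if $s>0$, since \eqref{eq:HL} on $[0,s]$ provides a function which is $C^1$ near $\sigma'$ and touches $h_s$ from above at $\sigma'$.

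For the flow property, let $s>0$, $z=W_{0,s}(\sigma')$ and $\sigma\in\RR$. Let $\sigma_s$ be the position at time $s$ of the segment joining $(0,q_{0,t}(\sigma))$ to $(t,\sigma)$. Then $\sigma_s$ is a minimiser for $\sigma$ on $[s,t]$, and $q_{0,t}(\sigma)$ is a minimiser for $\sigma_s$ on $[0,s]$. If $\sigma<W_{s,t}(z)$, then \eqref{eq:inv} and the continuity of $W_{s,t}$ give $\sigma_s<z$, and hence $q_{0,t}(\sigma)\le\sigma'$. If $\sigma>W_{s,t}(z)$, then $\sigma_s>z$, and hence $q_{0,t}(\sigma)>\sigma'$. Therefore $W_{0,t}(\sigma')=W_{s,t}(z)$.

\smallskip
c) Normalise the primitives by $h_0^k(0)=h_0(0)$. Then $h^k_s\to h_s$ locally uniformly, so limit points of minimisers for the $k$-th problem are minimisers for the limit problem. Suppose that $W^k_{s,t}(\sigma_k)\to z$ along a subsequence.

If $z>W_{s,t}(\sigma)$, pick a point strictly between these two numbers. By \eqref{eq:inv}, its minimisers for the $k$-th problem are at most $\sigma_k$ for large $k$, while its minimisers for the limit problem exceed $\sigma$. This is a contradiction. If $z<W_{s,t}(\sigma)$, continuity gives $\tilde\sigma<\sigma$ with $z<W_{s,t}(\tilde\sigma)$. A point strictly between these two numbers has minimisers larger than $\sigma_k$ for the $k$-th problem, and at most $\tilde\sigma$ for the limit problem. This is again a contradiction.

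\smallskip
d) Only the lines meeting the support of $G$ contribute. On such a line put $\hat G(\sigma)=\int_\sigma^\infty G$ and take $h_0^\ve=h_0+\ve\hat G$. By \eqref{eq:HL}, the quotient $D^\ve(\sigma)=(h^\ve_t(\sigma)-h_t(\sigma))/\ve$ lies between $\hat G(q_{0,t}(\sigma))$ and $\hat G(q^\ve_{0,t}(\sigma))$. It is therefore uniformly bounded, and constant on each side of a fixed bounded interval. Since $(\rho_t^\ve-\rho_t)/\ve=-\partial_\sigma D^\ve$, the claim on supports follows.

When the minimiser for $\sigma$ is unique, $q^\ve_{0,t}(\sigma)\to q_{0,t}(\sigma)$. By \eqref{eq:inv}, for almost every $\sigma$,
\[
\lim_{\ve\to0}D^\ve(\sigma)=\hat G(q_{0,t}(\sigma))=\int G(\sigma')\,\mathbf 1_{\sigma<W_{0,t}(\sigma')}\,d\sigma' .
\]
An integration by parts gives the stated limit on each line. We then integrate over the lines by dominated convergence.
\end{proof}

\end{document}
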